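# Convergence to equilibrium on every translation surface: a proof of Boshernitzan's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Boshernitzan's conjecture that the geodesic flow on every compact translation surface has Keplerian shear: the position at time $t$ becomes independent of the initial position and direction as $t\to\infty$. More strongly, once the maximal torus factor is removed, correlations of the directional flows tend to zero in measure with respect to the direction, with no averaging in time. Consequently circle averages converge in $L^2$, and the position of a random billiard ball in any rational polygon converges in total variation to the uniform law.

## 1. Introduction

Kurzweil's shrinking target theorem rests on the pairwise independence of the points $x+n\alpha$ for random $(x,\alpha)$. Chaika [C] extended the theorem to every translation surface for monotone targets, where long blocks of times can be treated together. His closing Questions 2 and 3 concern individual times. The basic problem at an individual time is whether the independence survives in higher genus, at least asymptotically. Boshernitzan conjectured that it does (see the open problems in [T]). We prove this conjecture.

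Let $M$ be a compact connected translation surface of area one, with set of cone points $\Sigma$. Let $F_\theta^t$ be the unit speed flow in direction $\theta$, and put $U_\theta^tg=g\circ F^t_\theta$. We normalize $d\theta$ to be a probability measure and write $e(s)=e^{2\pi is}$.

A *plane wave* is a continuous function $M\to S^1$ that equals a constant times $e(k\cdot x)$ in every flat chart, for some fixed $k\in\mathbb R^2$. Let $\mathcal E\subset L^2(M)$ be the closed span of the plane waves. It consists of the constants unless $M$ has a nonconstant affine map to a circle.

**Theorem 1.** *The following hold for every $M$.*

**(A)** *For all $\Phi,\Psi\in L^2(M\times S^1)$, as $t\to\infty$,*
$$\iint\Phi(F_\theta^tx,\theta)\Psi(x,\theta)\,dx\,d\theta\to\int\Big(\int\Phi\,dx\Big)\Big(\int\Psi\,dx\Big)d\theta .$$
*Moreover, $\int\Phi(F^t_\theta x,\theta)\,d\theta\to\iint\Phi$ in the norm of $L^2(M)$.*

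**(B)** *If $f,g\in L^2(M)$, $g\perp\mathcal E$, and $\rho$ is a positive Lipschitz function on $S^1$, then*
$$\lim_{t\to\infty}\int\big|\langle U_\theta^{t\rho(\theta)}g,f\rangle\big|\,d\theta=0 .$$

**(C)** *For every continuous $g$,*
$$\lim_{T\to\infty}\ \sup_{x\notin\Sigma}\ \frac1T\int_0^T\Big|\int g(F^t_\theta x)\,d\theta-\int_Mg\Big|\,dt=0 .$$

The first assertion of (A) is Boshernitzan's conjecture.

**Corollary 2.** *In any rational polygon, give a unit speed billiard ball any absolutely continuous initial law on phase space. The law of its position at time $t$ converges in total variation to normalized area.*

**Corollary 3.** *Let $T$ be any interval exchange of $\mathbb R/\mathbb Z$, and put $T_s(x)=T(x+s)$. Uniformly over intervals $A,B$,*
$$\mathrm{Leb}\{(s,x):x\in A,\ T_s^nx\in B\}\to|A||B|\qquad(n\to\infty).$$
*There is a sequence $\varepsilon_k\to0$, depending only on $T$, with the following property. For any integers $0<n_1<n_2<\cdots$ and any intervals $B_k$ with $|B_k|\ge\varepsilon_k$, almost every $(s,x)$ satisfies $T_s^{n_k}x\in B_k$ infinitely often.*

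### Previous results and what is new

- Kerckhoff, Masur and Smillie [KMS] proved unique ergodicity in almost every direction. This gives (A) after averaging over $t$. Without averaging, Keplerian shear was known for families of linear flows on tori [T], [BS]. I know of no earlier proof for a surface of genus at least two.
- Following [AF] and [AD], Arana-Herrera, Chaika and Forni [ACF] proved that almost every direction is weakly mixing exactly when $\mathcal E$ consists of constants. For those surfaces this gives (B) after averaging over $t$. Part (B) removes the averaging and covers all surfaces. It implies their theorem, which we do not use.
- When $\mathcal E$ consists of constants, (B) shows that every sequence $t_k\to\infty$ has a subsequence along which almost every direction is mixing. Convergence in measure cannot be replaced by convergence almost everywhere, since no direction is mixing (Katok [K]).
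- Chaika and Hubert [CH] proved that circles equidistribute along a set of radii of density one for *almost every* surface in each $SL_2(\mathbb R)$-orbit. Part (C) proves this for *every* surface, including those arising from billiards.

We obtain no rate of convergence. We do not settle equidistribution of circles for every centre and all radii simultaneously, or the sharp divergence criteria in Questions 2 and 3 of [C].

### Method

Sections 3 and 4 show that spectral measures are far from atomic at each prescribed small scale. Section 5 deduces that correlations are large only on a set of times of small dimension. Sections 6 and 7 show that the endpoints of a narrow fan of trajectories of length $t$ lie in flow boxes at heights whose distribution has positive dimension. The orbits of these endpoints are therefore nearly uncorrelated, whatever the large time $t$ is.

This scheme resembles the approach to Fourier decay in [BKS]. The study of integer classes near the tautological plane goes back to [V], [AF], [AD], [CF] and [ACF]. Here a Bessel inequality replaces the elimination of individual candidate eigenvalues.

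Constants $C,c>0$ may change from line to line. They depend on $M$ and on the fixed data $f,g,\rho$. We write $\mathbb P,\mathbb E$ for probability and expectation in $\theta$. In genus one $\mathcal E=L^2(M)$, so we assume genus at least two until the end of Section 7.

## 2. Renormalization

Measure directions from the vertical. Let $r_\theta$ be the rotation taking direction $\theta$ to the vertical, and put $a_\tau=\mathrm{diag}(2^\tau,2^{-\tau})$. For a function $\Psi$ on $SL_2(\mathbb R)$, or on a stratum, put
$$\mathcal A_\tau\Psi(A)=\int\Psi(a_\tau r_\theta A)\,d\theta .$$
We identify each surface $AM$ with $M$ by the affine map.

### 2.1. Hodge norms

Let $H=H^1(M,\mathbb R)$ and $d=\dim H$. Write $\|\cdot\|_A$ for the Hodge norm of $AM$ on $H$ and on $\Lambda^rH$. We use the following standard facts; see [F, §2] and [FM].

1. For $v\in\Lambda^rH$, we have $\|v\|_{BA}\le\|B\|^r\|v\|_A$.
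2. Let $\mathcal T$ be the tautological plane of classes of constant forms, and let $H_0$ be its symplectic complement. They are orthogonal for every $A$. On $\mathcal T$ the Hodge norm is the Euclidean norm of the form on $AM$.
3. The period map is holomorphic on the Teichmüller disc $SO(2)\backslash SL_2(\mathbb R)$. Near a given point, write the Hodge inner products as $\langle e^{2S}\cdot,\cdot\rangle$. Let $S_1,S_2$ be the partial derivatives of $S$ at that point in a conformal coordinate. They are symmetric, they anticommute with the Hodge star $\star$, and $S_2=\pm\star S_1$. Also $\Delta S=0$ at that point, because $S$ is a normal coordinate on Siegel space and holomorphic maps of Kähler manifolds are harmonic.
4. (Forni's gap.) The $S_i$ preserve $\mathcal T$ and $H_0$. With the coordinate suitably scaled, $S_1^2=1$ on $\mathcal T$ and $\|S_1|_{H_0}\|<1$.

Let $E^0\subset\Lambda^rH$ be the set of vectors whose norm is independent of $A$. For $r=1$ this is the Forni subspace, as in [AEM].

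**Lemma 2.1.**

(a) *$E^0$ is a subspace, and its orthogonal complement $E^+$ is independent of $A$. For $r=1$, $E^+$ is the symplectic complement of $E^0$.*

(b) *If $v\notin E^0$, then $\log\|v\|$ is subharmonic on the disc, with positive Laplacian almost everywhere.*

(c) *If a nonzero decomposable vector of $E^0$ represents the subspace $L\subset H$, then $L\subset H_0$ or $L\supset\mathcal T$.*

*Proof.* Let $P_i$ be the derivation of $\Lambda^rH$ induced by $S_i$. For a unit vector $v$, fact 3 gives $\partial_i\|v\|^2=2\langle P_iv,v\rangle$ and $\Delta\|v\|^2=4\sum_i\|P_iv\|^2$. Hence
$$\Delta\log\|v\|^2=4\sum_i\big(\|P_iv\|^2-\langle P_iv,v\rangle^2\big)\ge0 .$$
Equality means that $v$ is a common eigenvector of $P_1$ and $P_2$. Since $(S_1+iS_2)^2=0$, the operator $P_1+iP_2$ is nilpotent, so both eigenvalues then vanish.

Thus three conditions are equivalent for $v\neq0$: $v\in E^0$; $\log\|v\|$ is harmonic; $P_1v=P_2v=0$ at every point. Real analyticity gives (b).

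The third condition is linear, and it makes $\langle v,v'\rangle_A$ constant for every $v'$. For $r=1$ it follows that $\star v$ is constant, so $\star$ preserves $E^0$. This proves (a).

In (c), $L$ is invariant under $S_1$ and $S_2$. By fact 4, $L=(L\cap\mathcal T)\oplus(L\cap H_0)$. The first summand cannot be a line, since a common eigenvector would be killed by $S_1$. ∎

Let $\mathcal V\subset H$ be the span of the Poincaré duals of the core curves of all cylinders. It is a rational subspace.

**Lemma 2.2.** $\mathcal T\subset\mathcal V\subset E^+$.

*Proof.* A cylinder of area $a$ with core $\gamma$ gives $\|v\|^2\ge a\,v(\gamma)^2/|\gamma|^2$. The length $|\gamma|$ can be made arbitrarily small along the orbit. So $E^0$ annihilates all cores, and $\mathcal V\subset E^+$.

Cylinder directions are dense [M]. Take cores whose directions tend to a minimal uniquely ergodic direction [KMS]. A long straight line spends a fraction $O(\epsilon)$ of its time within $\epsilon$ of $\Sigma$. Every limit of the normalized length measures on these cores is therefore an invariant probability measure on $M\setminus\Sigma$, and so equals area. Hence the normalized homology classes tend to the asymptotic cycle, whose dual is a constant form. Two such directions give $\mathcal T\subset\mathcal V$. ∎

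### 2.2. A height function

Let $\mathcal M$ be the orbit closure of $M$ in its stratum. On $\mathcal M$, the function $\dim E^0$ is upper semicontinuous. The function $\dim\mathcal V$ is lower semicontinuous, because cylinders persist under small deformations.

Let $Z\subset\mathcal M$ be the set where $\dim E^0$ is larger than at $M$ for some $r$, or $\dim\mathcal V$ is smaller than at $M$. It is closed and invariant, and $M\notin Z$. The orbit of $M$ is dense, so these dimensions are constant on $\mathcal M\setminus Z$. There $E^+$ varies continuously and $\mathcal V$ is locally constant.

By Eskin, Mirzakhani and Mohammadi [EMM, Theorem 2.2 and Proposition 2.13], $Z$ is a finite union of affine invariant submanifolds, and there is an $SO(2)$-invariant function $u:\mathcal M\setminus Z\to[2,\infty)$ with the following properties. Its sublevel sets are relatively compact in $\mathcal M\setminus Z$, and for some $b,\tau_0>0$,
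$$u(BN)\le C\|B\|^Cu(N),\qquad \mathcal A_\tau u\le u/4+b\quad(\tau\ge\tau_0).\tag{1}$$

**Lemma 2.3.** *Let $N=AM$ and $u=u(N)$.*

(a) *Nonzero integer vectors of $\Lambda^rH$ have norm at least $u^{-C}$. Integer classes outside $\mathcal V$ have distance at least $u^{-C}$ from $\mathcal V$.*

(b) *$N$ has a triangulation by saddle connections of length at most $u^C$, with triangles of area at least $u^{-C}$.*

(c) *There is a linear choice of smooth closed forms $\beta(v)$ representing $v\in H$ and vanishing near $\Sigma$, with $\|\beta(v)\|_{C^2}\le u^C\|v\|_A$ in the flat coordinates of $N$. In particular, the dual of a closed curve of length $\ell$ has norm at most $u^C\ell$.*

*Proof.* On $\{u\le4b\}$ these statements hold with uniform constants by compactness. For (c), use bump forms dual to a homology basis avoiding $\Sigma$.

If $u(N)>4b$, then by (1) some $a_{\tau_0}r_\theta N$ has height at most $u(N)/2$. Iterating gives $N=BN'$ with $u(N')\le4b$ and $\|B\|\le u^C$. Transport the statements by $B$. ∎

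### 2.3. Contraction

Let $\mathcal I_j$ be the nested partitions of the circle into $4^j$ equal arcs. Let $\theta_j$ be the midpoint of the arc containing $\theta$, and put
$$A_j=a_jr_{\theta_j},\qquad u_j=u(A_jM),\qquad\|\cdot\|_j=\|\cdot\|_{A_j}.$$
These are $\mathcal I_j$-measurable. The matrices $A_j$, $A_{j+1}$ and $a_jr_\theta$ differ by bounded left factors, so their heights and norms are comparable. By (1), $\mathbb Eu_j\le C$.

**Lemma 2.4.** *There is $\alpha\in(0,1)$ such that for all nonzero $v\in E^+$ and $0\le j\le n$,*
$$\mathbb E\big[\|v\|_n^{-\alpha}\mid\mathcal I_j\big]\le Cu_j\,2^{-c(n-j)}\|v\|_j^{-\alpha}.\tag{2}$$

*Proof.* We use the method of Margulis functions. The drift $\mathcal A_{\tau_0}\log\|v\|-\log\|v\|$ is positive by Lemma 2.1. By compactness it is bounded away from zero on $\{u\le4b\}$, uniformly in $v$. The drift of $\log u$ is bounded above everywhere, and is at most $-\log2$ on $\{u>4b\}$.

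So for small $\eta>0$, the function $\eta\log u(AM)-\log\|v\|_A$ has uniformly negative drift. It also has bounded increments. The inequality $e^x\le1+x+x^2$ for $|x|\le1$ shows that, for small $\alpha$,
$$\Psi(A)=u(AM)^{\alpha\eta}\|v\|_A^{-\alpha}\quad\text{satisfies}\quad\mathcal A_{\tau_0}\Psi\le\lambda\Psi,$$
where $\lambda<1$ is independent of $v$.

The spherical function $\phi(B)=\int|Br_\theta e_1|^{-c}d\theta$, with $0<c<1$, satisfies $\mathcal A_{\tau_0}\phi=\phi(a_{\tau_0})\phi$ and $\phi(a_\tau)\le C2^{-c\tau}$. Choose $c$ so small that $\phi(a_{\tau_0})>\lambda$.

Fix $A$. The radial function $h(B)=\int\Psi(Br_\theta A)\,d\theta$ satisfies $\mathcal A_{\tau_0}h\le\lambda h$. Let $m$ be the infimum of $h/\phi$ on $\{\|B\|\le2^{\tau+\tau_0}\}$, so that $0<m\le\Psi(A)$. On $\{\|B\|\le2^\tau\}$ we get $h/\phi\ge m\phi(a_{\tau_0})/\lambda>m$. The infimum is therefore approached in the outer annulus, where $h$ is comparable to $h(a_\tau)$. Hence
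$$\mathcal A_\tau\Psi(A)=h(a_\tau)\le C2^{-c\tau}\Psi(A).$$

This gives (2) for $j=0$. For $j\ge1$, write $a_jr_{\theta-\theta_j}a_{-j}=B\,r_{\theta'}$, where $B$ is bounded and lower triangular, and $\tan\theta'=4^j\tan(\theta-\theta_j)$. Then $a_nr_\theta$ differs from $a_{n-j}r_{\theta'}A_j$ by a bounded left factor. On the arc, $d\theta'/d\theta\asymp4^j$. Changing variables gives (2). ∎

## 3. Approximate plane waves carry little mass

In Sections 3–7, fix a continuous $g\perp\mathcal E$ with $\|g\|_2=1$.

Let $\Gamma=\mathcal V\cap H^1(M,\mathbb Z)$. Write $z\in\Gamma$ as $z=k_z+z'$, where $k_z\in\mathcal T$ is viewed as a constant form and $z'\in H_0$. By Lemma 2.2, $z'\in E^+$.

Choose $\beta_j$ as in Lemma 2.3(c) for each surface $A_jM$. Fix $p\in M$ and define
$$\varphi_{z,j}(x)=e\Big(\int_p^x\big(k_z+\beta_j(z')\big)\Big).$$
This is well defined because the integrand has integer periods. Put
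$$\Gamma_j=\{z\in\Gamma:\|z'\|_j\le u_j^{-C_0}\},\qquad c_{z,j}=\langle g,\varphi_{z,j}\rangle\,1_{\Gamma_j}(z).$$
By Lemma 2.3(a), we can fix $C_0$ so that the vectors $k_z$, $z\in\Gamma_j$, are $u_j^{-C_0}$-separated in $\|\cdot\|_j$. If $z'=0$, then $\varphi_{z,j}$ is a plane wave and $c_{z,j}=0$.

**Proposition 3.1.** *Let $\mathcal R_n(\varepsilon)=\sum_{z:\|z'\|_n\le\varepsilon}|c_{z,n}|^2$. Then*
$$\lim_{\varepsilon\to0}\limsup_{n\to\infty}\mathbb E\min(1,\mathcal R_n(\varepsilon))=0 .$$

*Proof.* **A Bessel inequality.** Triangulate $A_jM$ as in Lemma 2.3. Suppose that functions $\psi_z$, $z\in\Gamma_j$, have the form $e(k_z\cdot x)h_z(x)$ on each triangle $\triangle$, with $\|h_z\|_{C^2}\le1$. Extend $h_z$ to $\mathbb R^2$ with Sobolev $H^2$-norm at most $u_j^C$. Plancherel and Cauchy–Schwarz give
$$\Big|\int_\triangle g\bar\psi_z\Big|^2\le u_j^C\int|\widehat{g1_\triangle}(\xi)|^2(1+|\xi-k_z|)^{-4}\,d\xi .$$
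Summing over the separated set of $k_z$ and over the triangles gives
$$\sum_{z\in\Gamma_j}|\langle g,\psi_z\rangle|^2\le u_j^C.\tag{3}$$
In particular, $\sum_z|c_{z,j}|^2\le u_j^C$.

**Changing the scale.** We claim that for $j\ge1$,
$$\sum_{z'\ne0}|c_{z,j}-c_{z,j-1}|^2\,\|z'\|_j^{-\alpha}\le u_j^C.\tag{4}$$
If $z$ belongs to exactly one of $\Gamma_j$ and $\Gamma_{j-1}$, then $\|z'\|_j\ge u_j^{-C}$. These terms are bounded by (3) at levels $j$ and $j-1$.

If $z$ belongs to both, then $\varphi_{z,j-1}=\varphi_{z,j}\,e(h)$, where $h(x)=\int_p^x(\beta_{j-1}-\beta_j)(z')$. The integrand is exact, and $\|h\|_{C^2}\le u_j^C\|z'\|_j$. So (3) applies to
$$\psi_z=(\varphi_{z,j}-\varphi_{z,j-1})/(u_j^C\|z'\|_j).$$
Since $\|z'\|_j\le1$, this proves (4).

**Summing over scales.** Put $c_{z,-1}=0$ and
$$Y_j=\sum_z|c_{z,j}-c_{z,j-1}|^2\,1\{\|z'\|_n\le\varepsilon\}.$$
The triangle inequality in $\ell^2$ gives $\mathcal R_n(\varepsilon)^{1/2}\le\sum_{j=0}^nY_j^{1/2}$.

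The coefficients in $Y_j$ are $\mathcal I_j$-measurable. For $j\ge1$, Markov's inequality, (2) and (4) therefore give
$$\mathbb E[Y_j\mid\mathcal I_j]\le u_j^C\varepsilon^\alpha2^{-c(n-j)}.$$
Choose $\eta\in(0,1/2]$ with $C\eta\le1$. By Jensen's inequality and $\mathbb Eu_j\le C$,
$$\mathbb E\,\mathcal R_n(\varepsilon)^\eta\le\sum_{j=0}^n\mathbb EY_j^\eta\le(\mathbb EY_0)^\eta+C\varepsilon^{\alpha\eta}.$$
Finally, $\sum_z|c_{z,0}|^2<\infty$, and (2) shows that $\mathbb P(\|z'\|_n\le\varepsilon)\to0$ whenever $z'\ne0$. So $\mathbb EY_0\to0$ as $n\to\infty$, by dominated convergence. ∎

## 4. Spectral measures are spread out at each scale

We need an approximate form of Veech's criterion [V].

**Lemma 4.1.** *Let $N$ range over a compact subset of the stratum, and let $U_{\rm h},U_{\rm v}$ be the unitary groups of its horizontal and vertical flows. For every $\varepsilon>0$ there is $\delta>0$ with the following property. Suppose $\|\psi\|_2=1$, $\sigma\in\mathbb R$, and*
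$$\int_0^1\big(\|U_{\rm h}^s\psi-\psi\|^2+\|U_{\rm v}^s\psi-e(\sigma s)\psi\|^2\big)ds\le\delta .$$
*Then some $z\in H^1(N,\mathbb Z)$ satisfies $\|z-\sigma\,dy\|\le\varepsilon$. If $\sigma=0$, then also $|\int\psi|\ge1/2$.*

*Proof.* Fix a small $r>0$. A vertical unit segment spends time $O(r)$ within $r$ of $\Sigma$. Since $|\psi|$ is almost invariant under the vertical flow, the integral of $|\psi|^2$ over this neighbourhood is $O(r+\delta)$.

Cover the complement by boundedly many axis-parallel flat squares avoiding $\Sigma$. Choose them so that chains of bounded length, with consecutive overlaps of area bounded below, connect any two squares and follow a homology basis. The bounds depend only on $r$ and the compact set.

On each square, $e(-\sigma y)\psi$ is within $O_r(\sqrt\delta)$ of a constant in $L^2$. To see this, compare two points by one horizontal and one vertical move, and integrate over both points. The overlaps show that the moduli of these constants agree up to $O_r(\sqrt\delta)$. They are therefore close to $1$.

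Going around a closed chain $\gamma$ now gives $e(\sigma\int_\gamma dy)=1+O_r(\sqrt\delta)$. Rounding the periods of $\sigma\,dy$ gives $z$. If $\sigma=0$, the constants themselves agree up to $O_r(\sqrt\delta)$, which gives the last assertion. ∎

Let $\mu_\theta$ be the spectral measure of $g$, so that
$$\widehat\mu_\theta(t):=\int e(t\sigma)\,d\mu_\theta(\sigma)=\langle U_\theta^tg,g\rangle .$$
Call an interval $Q$ of positive mass *$w$-concentrated* if the measure conditioned on $Q$ has variance less than $w|Q|^2$.

Choose $\zeta\in[0,1]$ uniformly and independently of $\theta$. Let $\mathcal D_j$ be the partition of $\mathbb R$ into the intervals $\zeta+2^{-j}[i,i+1)$. Let $\mathrm{con}_j(w)$ be the total $\mu_\theta$-mass of its $w$-concentrated intervals.

**Proposition 4.2.** $\displaystyle\lim_{w\to0}\limsup_{j\to\infty}\mathbb E_{\theta,\zeta}\,\mathrm{con}_j(w)=0$.

*Proof.* We choose parameters in the order $R,\lambda,\varepsilon,\delta,D,w$. The number $R$ and the integer $D$ are large, and the others are small. Put $n=j+D$. Discard the directions with $u_n>R$, which have measure at most $C/R$.

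For $Q\in\mathcal D_j$, let $g_Q$ be the spectral projection of $g$ to $Q$, and let $\sigma_Q$ be the conditional mean of $\mu_\theta$ on $Q$. Thus $\|g_Q\|^2=\mu_\theta(Q)$.

**Transverse regularity.** Let $U_\perp$ be the unitary group of the flow perpendicular to $\theta$. Plancherel's theorem for Hilbert-valued functions gives
$$\mathbb E_\zeta\sum_Q\|(U_\perp^a-1)g_Q\|^2=\int\Big(\frac{\sin\pi s}{\pi s}\Big)^2\big\|(U^a_\perp-1)U_\theta^{2^js}g\big\|^2ds.\tag{5}$$
The points at which the rectangle with sides $a$ and $2^js$ cannot be developed without meeting $\Sigma$ have total area at most $C|a2^js|$. Since $g$ is continuous, (5) is at most some $\epsilon_D$ for all $|a|\le2^{-n}$, where $\epsilon_D\to0$ as $D\to\infty$, uniformly in $j$ and $\theta$.

Discard the intervals $Q$ with
$$\int_0^1\|(U_\perp^{2^{-n}s}-1)g_Q\|^2ds>\tfrac\delta2\|g_Q\|^2 .$$
Their expected total mass is at most $2\epsilon_D/\delta$.

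**Boundary effects.** Discard also the concentrated intervals with $\sigma_Q$ within $\lambda2^{-j}$ of $\partial Q$. If $w<\lambda^2/2$, at least half the mass of each lies within $2\lambda2^{-j}$ of the grid. Their expected total mass is therefore at most $8\lambda$.

**The remaining concentrated intervals.** For such a $Q$ and $0\le s\le1$,
$$\|U_\theta^{2^ns}g_Q-e(2^n\sigma_Qs)g_Q\|^2\le4\pi^24^Dw\,\|g_Q\|^2 .$$
For small $w$, Lemma 4.1 therefore applies to $\psi=g_Q/\|g_Q\|$ on $N=a_nr_\theta M$. It gives an integer class $z=z(Q)$ within $\varepsilon$ of $2^n\sigma_Q\,dy$.

If $\varepsilon$ is small in terms of $R$, Lemma 2.3(a) gives $z\in\mathcal V$. Moreover $\|z'\|_n\le C\varepsilon$ and $z\in\Gamma_n$. Taking $\varepsilon<\lambda$ ensures that distinct intervals give distinct classes.

On $N$, the function $\varphi=\varphi_{z,n}$ satisfies
$$d\varphi=2\pi i\big(2^n\sigma_Q\,dy+O_R(\varepsilon)\big)\varphi.\tag{6}$$
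Thus $\psi\bar\varphi$ satisfies the hypothesis of Lemma 4.1 with $\sigma=0$ and error $2\delta+O_R(\varepsilon^2)$. For small $\varepsilon$ and $\delta$, we conclude that $|\langle g_Q,\varphi\rangle|\ge\|g_Q\|/2$.

Write $U_\theta^t=e(tP)$ with $P$ self-adjoint. By (6), $\|(P-\sigma_Q)\varphi\|\le C_R\varepsilon2^{-n}$. The spectral theorem and Cauchy–Schwarz give
$$|\langle g-g_Q,\varphi\rangle|^2\le C_R\varepsilon^24^{-n}\int_{\mathbb R\setminus Q}|\sigma-\sigma_Q|^{-2}d\mu_\theta(\sigma).$$
The sum of the right side over the remaining intervals is at most $C_R\varepsilon^2\lambda^{-2}$. Also,
$$\mu_\theta(Q)\le8|c_{z,n}|^2+8|\langle g-g_Q,\varphi\rangle|^2 .$$

Altogether,
$$\mathbb E\,\mathrm{con}_j(w)\le\frac CR+8\lambda+\frac{2\epsilon_D}\delta+\frac{C_R\varepsilon^2}{\lambda^2}+8\,\mathbb E\min(1,\mathcal R_n(C\varepsilon)).$$
By Proposition 3.1 and the order of choices, the upper limit as $j\to\infty$ can be made arbitrarily small. ∎

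## 5. Large correlations are sparse

The next lemma is a flattening statement of the kind found in [RS] and [BKS]. We give a direct proof of the version we need.

**Lemma 5.1.** *Given $\eta\in(0,1/4)$ and $w\in(0,1)$, there are integers $D,k$ and a constant $C$ with the following property. Let $\nu$ be a probability measure on $[0,1)$, and let $J=qD$ with $q\in\mathbb N$. Let $G$ be the set of points whose dyadic interval of length $2^{-iD}$ is $w$-concentrated for at most $\eta q$ indices $i\in\{0,\dots,q-1\}$. Then*
$$\sum_{m\in\mathbb Z,\ |m|\le2^J}\ \sup_{[m,m+1]}\big|\widehat{\nu|_G}\big|^{2k}\le C2^{4\eta J}.$$

*Proof.* Take $D$ large and $k=4^D$. Let $X_1,\dots,X_k$ be independent with law $\nu$, and let $S$ be their sum. Let $\mathcal F_i$ record their dyadic intervals of length $2^{-iD}$. Fix $y\in\mathbb R$ and put
$$S_i=\mathbb E[S\mid\mathcal F_i],\qquad\xi_i=\frac{2^{iD}(S_{i+1}-S_i)}{\sqrt k},\qquad Z_i=\exp\Big(-\frac{2^{iD}|S_i-y|}{\sqrt k}\Big).$$

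Given $\mathcal F_i$, the variable $\xi_i$ is a sum of $k$ independent centred variables bounded by $k^{-1/2}$. Hoeffding's lemma gives $\mathbb E[e^{|\xi_i|/\eta}\mid\mathcal F_i]\le C_\eta$. With $a=2^{iD}(S_i-y)/\sqrt k$, we have
$$Z_{i+1}\le Z_i\,e^{|\xi_i|}\,e^{-(2^D-1)|a+\xi_i|}.$$
Hölder's inequality yields
$$\mathbb E[Z_{i+1}\mid\mathcal F_i]\le C_\eta Z_i\ \mathbb E\big[e^{-(2^D-1)|a+\xi_i|}\mid\mathcal F_i\big]^{1-\eta}.\tag{7}$$

Call step $i$ *good* if at least half of the $k$ recorded intervals are not $w$-concentrated. At a good step, the conditional variance of $\xi_i$ is at least $(w-4^{-D})/2\ge w/4$. The Berry–Esseen theorem then gives
$$\mathbb P(|a+\xi_i|\le s\mid\mathcal F_i)\le C_w(s+2^{-D})\qquad(s\ge0).$$
So (7) is at most $C_*2^{-(1-\eta)D}Z_i$ at good steps, and at most $C_*Z_i$ at all steps. Here $C_*$ depends only on $\eta$ and $w$. If $q'$ is the number of good steps, iteration gives
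$$\mathbb E\big[Z_q\,2^{(1-\eta)Dq'}\big]\le C_*^q .$$

Choose $D$ with $C_*\le2^{\eta D}$. If all the $X_l$ lie in $G$, then $q'\ge(1-2\eta)q$. If $|S-y|\le2^{-J}$, then $Z_q\ge e^{-2\sqrt k}$. Hence the measure $\nu'=(\nu|_G)^{*k}$ gives mass at most $C2^{-(1-4\eta)J}$ to every interval of length $2^{-J}$.

Convolve $\nu'$ with the uniform density on an interval of length $2^{-J-3}$. The result has integral at most $1$ and supremum at most $C2^{4\eta J}$. Plancherel gives
$$\int_{|\xi|\le2^{J+1}}|\widehat{\nu'}(\xi)|^2d\xi\le C2^{4\eta J}.$$
The same argument applied to $x\,d\nu'(x)$ bounds the derivative of $\widehat{\nu'}$. Conclude using $\sup_{[m,m+1]}|h|^2\le2\int_m^{m+1}(|h|^2+|h'|^2)$. ∎

Fix $\gamma\in(0,1)$. Let $\mathcal W(n,J)$ be the set of measures of mass at most one on $[-2^n,2^n]$ that give mass at most $2^{-\gamma J}$ to every interval of length $2^{n-J}$. Put
$$X_{n,J}(\theta)=\sup_{W\in\mathcal W(n,J)}\int|\widehat\mu_\theta|\,dW .$$
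This function is lower semicontinuous in $\theta$, hence measurable.

**Proposition 5.2.** *For each $\gamma$, we have $\displaystyle\lim_{J\to\infty}\limsup_{n\to\infty}\mathbb EX_{n,J}=0$.*

*Proof.* Let $\varepsilon>0$ and $\eta=\gamma/8$. By Proposition 4.2, choose $w$ so that $\mathbb E\,\mathrm{con}_j(w)\le\varepsilon\eta$ for all large $j$. Take $D,k$ from Lemma 5.1, and put $q=\lceil J/D\rceil$ and $j=n-qD$.

Let $G$ be the set of points lying in a concentrated interval of $\mathcal D_{j+iD}$ for at most $\eta q$ indices $0\le i<q$. For large $n$, Markov's inequality gives $\mathbb E_{\theta,\zeta}\,\mu_\theta(G^c)\le\varepsilon$.

For $Q\in\mathcal D_j$, let $\nu$ be $\mu_\theta$ conditioned on $Q$. Apply Lemma 5.1 after rescaling $Q$ to $[0,1)$. Unit frequency intervals then correspond to time intervals of length $2^j\le2^{n-J}$. So every $W\in\mathcal W(n,J)$ satisfies
$$\int\big|\widehat{\nu|_G}\big|^{2k}dW\le C2^{4\eta J-\gamma J}=C2^{-\gamma J/2}.$$
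Apply Hölder's inequality and sum over $Q$ with weights $\mu_\theta(Q)$. This gives $X_{n,J}\le\mu_\theta(G^c)+C2^{-\gamma J/(4k)}$, which proves the proposition. ∎

## 6. Separation of vertical periods

Write $\omega=\omega^0+\omega^+$ for the decomposition $\Lambda^rH=E^0\oplus E^+$.

**Lemma 6.1.** *There is $C_2$ such that, for each $r$,*
$$\lim_{Y\to\infty}\limsup_{n\to\infty}\ \mathbb P\big(\exists\text{ integer }\omega\in\Lambda^rH:\ \|\omega^0\|\le Y,\ 0<\|\omega^+\|_n\le Y^{-C_2}\big)=0 .$$

*Proof.* Let $\Omega_j$ be the set of integer $\omega$ with $\|\omega^0\|\le Y$ and $0<\|\omega^+\|_j\le1$. By Lemma 2.3(a), $|\Omega_j|\le(Yu_j)^C$. A vector as in the statement belongs to $\Omega_0$, or to $\Omega_j\setminus\Omega_{j-1}$ for some $1\le j\le n$.

The finite set $\Omega_0$ contributes $o(1)$ to the probability, by (2). A vector of $\Omega_j\setminus\Omega_{j-1}$ has $\|\omega^+\|_j\ge1/C$. By (2), this set contributes conditional probability, given $\mathcal I_j$, at most
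$$\min\big(1,(Yu_j)^CY^{-\alpha C_2}2^{-c(n-j)}\big).$$
Take $C_2=2C/\alpha$, with $C\geq 1$, and use $\min(1,x)\le x^{1/C}$. The expectations then sum over $j$ to $O(1/Y)$. ∎

For $m\in H$, let $x_\theta(m)$ and $y_\theta(m)$ be the horizontal and vertical holonomy of its Poincaré dual on $a_nr_\theta M$. These functionals vanish on $H_0$ and are orthonormal coordinates on $\mathcal T$. Write $\|\cdot\|_{n,\theta}$ for the Hodge norm of that surface.

Call $\theta$ *$(n,K)$-resonant* if some $m\in H^1(M,\mathbb Z)$ satisfies
$$\|m\|_{n,\theta}\le K,\qquad|x_\theta(m)|\ge1,\qquad|y_\theta(m)|\le K^{-C_1}.$$

**Proposition 6.2.** *For a suitable integer $C_1$,*
$$\lim_{K\to\infty}\limsup_{n\to\infty}\mathbb P(\theta\text{ is }(n,K)\text{-resonant})=0 .$$

*Proof.* Let $q$ be a large integer, chosen at the end. Put $C_1=dq^d+1$ and $K_i=K^{q^i}$. For $0\le i\le d$, define
$$L_i(\theta)=\mathrm{span}\{m\in H^1(M,\mathbb Z):\ \|m\|_{n,\theta}\le K_i,\ |y_\theta(m)|\le K_iK^{-C_1}\}.$$
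These spaces increase with $i$. If $\theta$ is resonant, then $L_0(\theta)\ne0$, so $L_i(\theta)=L_{i+1}(\theta)$ for some $i<d$. We then say that $\theta$ has *type $i$*. It suffices to bound the probability of each type.

**The subspace is constant on long arcs.** Fix $i$ and put $\ell=\lfloor(q/4)\log_2K_i\rfloor$. Let $\theta,\theta'$ lie in one arc $I\in\mathcal I_{n-\ell}$. The matrix $a_nr_{\theta'-\theta}a_{-n}$ has norm at most $CK_i^{q/2}$, and its bottom row tends uniformly to $(0,1)$ as $n\to\infty$. So for large $K$, and then large $n$, we have $L_i(\theta)\subset L_{i+1}(\theta')$.

All directions of type $i$ in $I$ therefore have the same space $L_i=L$. If there are any such directions, let $\omega=\omega(I)$ be a primitive integer generator of $\Lambda^{\dim L}L$. Put $Y=K_i^d$. The wedge of a basis of $L$ chosen from the defining set of $L_i(\theta)$ is a nonzero integer multiple of $\omega$. Hence every $\theta\in I$ of type $i$ satisfies
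$$\|\omega\|_{n,\theta}\le Y,\qquad\|\iota_{y_\theta}\omega\|_{n,\theta}\le dYK^{-C_1}\le d/K,\tag{8}$$
where $\iota$ denotes contraction.

**The component $\omega^+$ is nonzero.** Suppose $\omega\in E^0$. Since $x_\theta$ does not vanish on $L$, Lemma 2.1(c) gives $L\supset\mathcal T$. Thus
$$\|\iota_{y_\theta}\omega\|_{n,\theta}=\|\omega\|_{n,\theta}=\|\omega\|_0\ge1/C .$$
This contradicts (8) for large $K$.

**Conclusion.** By (8), $\|\omega^0\|\le Y$. Lemma 6.1 shows that the arcs with $\|\omega^+\|_{n-\ell}\le Y^{-C_2}$ have total measure tending to zero in the double limit.

On any other arc, apply (2) to the fixed vector $\omega(I)^+$. By (8), the conditional probability of type $i$ is at most
$$Cu_{n-\ell}\,2^{-c\ell}\,Y^{\alpha(1+C_2)}\le Cu_{n-\ell}\,K_i^{\alpha d(1+C_2)-cq/4}.$$
Choose $q$ so that the exponent is negative, and take expectations. ∎

## 7. The estimate at a prescribed time

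Fix $\rho$ as in (B). Choose, in this order, a large $R$, a small $\delta$, a small $\kappa$, and a large power of two $K$. Put
$$J=(2C_1+1)\log_2K,\qquad\gamma=1/(4C_1+2),$$
so that $2^{-\gamma J}=K^{-1/2}$. For large $t$, define $n$ by $K2^n\le t<K2^{n+1}$. All $o(1)$ terms below refer to $t\to\infty$ with the parameters fixed.

Call $\theta_0$ *good* if $u_n(\theta_0)\le R$, $X_{n,J}(\theta_0)\le\kappa$, and $\theta_0$ is not $(n,K^2)$-resonant. By Propositions 5.2 and 6.2, for $K$ large and then $n$ large, the arcs of $\mathcal I_n$ containing no good direction have total measure at most $C/R$.

Let $I\in\mathcal I_n$ contain a good $\theta_0$. Put $N=a_nr_{\theta_0}M$, and let $N_\delta$ be the $100\delta$-neighbourhood of $\Sigma$ in $N$. For $x\notin\Sigma$, put $p_\theta=F_\theta^{t\rho(\theta)}x$, which is defined for almost every $\theta$. We write $\operatorname{avg}$ for normalized integrals.

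**Lemma 7.1.** *Uniformly in $I$, $x$, and measurable functions $\chi$ with $|\chi|\le1$,*
$$\operatorname*{avg}_{0\le s\le\delta2^n}\Big|\operatorname*{avg}_{\theta\in I}\chi(\theta)g(F_\theta^sp_\theta)\Big|\le C_R\delta^{-3}\kappa^{1/2}+C\,\mathbb P(p_\theta\in N_\delta\mid I)+o(1).\tag{9}$$

*Proof.* Cover $N\setminus N_\delta$ by at most $C_R\delta^{-2}$ embedded axis-parallel squares $B$ of side $\delta$, each meeting this set. Assign each point $p\notin N_\delta$ to one square containing it. Let $h(p)\in[0,\delta2^n]$ be the $F_{\theta_0}$-time from the base of that square to $p$. Let $p_B(a,s)$ be the point at $F_{\theta_0}$-time $s$ above the point a fraction $a\in[0,1]$ along the base of $B$.

**Reduction to one direction.** In $N$, the flows $F_\theta^{2^ns}$, $\theta\in I$, have speed at most $10$. Suppose $p$ is assigned to $B$ and $0\le s\le\delta2^n$. The points $F_\theta^sp$ and $F_{\theta_0}^{h(p)}p_B(a,s)$ lie in one flat disc of $N$. They differ by $O(\delta)$ horizontally and $O(16^{-n})$ vertically. Their distance in $M$ is thus $O(2^{-n})$, and
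$$g(F_\theta^sp)=(U_{\theta_0}^{h(p)}g)(p_B(a,s))+o(1).$$

Let $I_B$ be the set of $\theta\in I$ for which $p_\theta$ is assigned to $B$, and define
$$g_B=\operatorname*{avg}_{\theta\in I}\,1_{I_B}(\theta)\chi(\theta)\,U_{\theta_0}^{h(p_\theta)}g .$$
Averaging over $a$ and $s$, we see that the contribution of $I_B$ to (9) is at most
$$\delta^{-2}\int_B|g_B|+o(1)\le\delta^{-1}\|g_B\|_2+o(1).$$

Let $W$ be the image under $(\theta,\theta')\mapsto h(p_\theta)-h(p_{\theta'})$ of the normalized measure on $I^2$, restricted to $I_B^2$. Then
$$\|g_B\|_2^2\le\int|\widehat\mu_{\theta_0}|\,dW .$$
It remains to show that $W\in\mathcal W(n,J)$, since this gives $\|g_B\|_2^2\le\kappa$.

**Separation of heights.** Suppose $\theta,\theta'\in I_B$ and $|h(p_\theta)-h(p_{\theta'})|\le2^{n-J}$. Follow the trajectory from $x$ to $p_\theta$, cross $B$ to $p_{\theta'}$, and return along the other trajectory. This closed curve has length at most $CK$ in $N$. Its dual integer class $m$ has norm at most $C_RK\le K^2$.

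Since $\rho$ is Lipschitz and $|I|\asymp4^{-n}$, the holonomy in $N$ of the trajectory from $x$ to $p_\theta$ is
$$\big(\pm2^nt\rho(\theta_0)(\theta-\theta_0),\ 2^{-n}t\rho(\theta_0)\big)+o(1).$$
Therefore
$$|y_{\theta_0}(m)|\le2^{-J}+o(1)\le K^{-2C_1},\qquad|x_{\theta_0}(m)|\ge cK4^n|\theta-\theta'|-1 .$$
As $\theta_0$ is not $(n,K^2)$-resonant, $|x_{\theta_0}(m)|<1$. So $|\theta-\theta'|\le C|I|/K$.

Thus the directions whose heights lie in a given interval of length $2^{n-J}$ form a fraction at most $C/K\le K^{-1/2}$ of $I$. By Fubini's theorem, $W\in\mathcal W(n,J)$. ∎

**Proof of (B) for continuous $f$ and continuous $g\perp\mathcal E$.** For every $s$,
$$\langle U_\theta^{t\rho(\theta)}g,f\rangle=\int g(F_\theta^sp_\theta)\,\overline{f(F_\theta^sx)}\,dx .$$
For $x\notin N_\delta$, $\theta\in I$ and $0\le s\le\delta2^n$, we have $f(F_\theta^sx)=f(F_{\theta_0}^sx)+o(1)$, as in the lemma.

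Choose $\chi(\theta)$ of modulus one so that its product with the correlation is nonnegative. Average over $\theta\in I$ and $s$, and integrate (9) in $x$. The set $N_\delta$ has area $O(\delta^2)$, and $x\mapsto p_\theta$ preserves area. Summing over the arcs gives
$$\limsup_{t\to\infty}\int|\langle U_\theta^{t\rho(\theta)}g,f\rangle|\,d\theta\le C/R+C\delta^2+C_R\delta^{-3}\kappa^{1/2}.$$
Let $\kappa\to0$, then $\delta\to0$, then $R\to\infty$. ∎

**Proof of (C) for continuous $g\perp\mathcal E$.** Take $\rho=\chi=1$, fix $x$, and average (9) over $t\in[K2^n,K2^{n+1})$. The choice of $\theta_0$ depends on $n$ but not on $t$.

For each $\theta\in I$, the point $p_\theta$ traces a straight line of length comparable to $K$ in $N$. It spends a fraction at most $C_R\delta$ of its time in $N_\delta$. Shifting $t$ by $s\le\delta2^n$ changes the average by $O(\delta)$. Hence, uniformly in $x$,
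$$\operatorname*{avg}_{K2^n\le t<K2^{n+1}}\Big|\int g(F_\theta^tx)\,d\theta\Big|\le C/R+C_R\delta+C_R\delta^{-3}\kappa^{1/2}+o(1).$$
Sum over the dyadic blocks and take the same limits. ∎

## 8. Completion of the proofs

**Parts (B) and (C).** The frequencies of plane waves form the discrete group $\mathcal T\cap H^1(M,\mathbb Z)$, of rank $r\le2$. A basis defines a locally affine map $M\to\mathbb R^r/\mathbb Z^r$. It takes area to Haar measure, since nonconstant plane waves have mean zero.

The projection to $\mathcal E$ is averaging over the fibres of this map. The fibre average of a continuous function is continuous on the torus. Indeed, for $r=2$ the map is a branched cover, and for $r=1$ the length measures on the fibres vary continuously.

Consequently continuous functions are dense in $\mathcal E^\perp$, and (B) follows from Section 7. Also, the projection to $\mathcal E$ of a continuous function is a uniform limit of linear combinations of plane waves. Circle averaging multiplies a plane wave of frequency $k\ne0$ by the Bessel factor $J_0(2\pi|k|t)$, which tends to zero. This completes (C).

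**Part (A).** For the weak convergence, it suffices to take $\Phi=g(x)b(\theta)$ and $\Psi=f(x)b'(\theta)$ with $b,b'$ bounded, where $g$ is a plane wave or $g\perp\mathcal E$. Constants give equality. Other plane waves are handled by the Riemann–Lebesgue lemma. The case $g\perp\mathcal E$ follows from (B).

Norm convergence follows by the usual velocity averaging argument. Let $U^t$ be the unitary group on $L^2(M\times S^1)$, let $\Pi$ be integration in $\theta$, and put $S=\varepsilon^{-1}\int_0^\varepsilon U^s\,ds$ for small $\varepsilon$. Then
$$(\Pi S)(\Pi S)^*=\varepsilon^{-1}\iint(1-|s|/\varepsilon)_+\,U_\theta^s\,ds\,d\theta .$$
Removing $|s|<\varepsilon'$ changes this operator by at most $2\varepsilon'/\varepsilon$ in norm. What remains has a bounded integral kernel, because two points are joined by boundedly many segments of length at most $\varepsilon$. So $\Pi S$ is compact.

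The weak convergence of $U^t\Phi$ now gives $\Pi SU^t\Phi\to\iint\Phi$ in norm. Finally, $\|\Pi U^t\Phi-\Pi SU^t\Phi\|\le\|\Phi-S\Phi\|$, which tends to zero with $\varepsilon$. Theorem 1 is proved. ∎

**Proof of Corollary 2.** Unfold the polygon, and lift the initial law to a density $\Phi$ on $M\times S^1$. The density of the position on $M$ at time $t$ is $\Pi U^{-t}\Phi$. Part (A) also holds as $t\to-\infty$, by reversing directions. Approximating $\Phi$ in $L^1$ by bounded functions gives $\Pi U^{-t}\Phi\to1$ in $L^1$. Now project to the polygon. ∎

**Proof of Corollary 3.** Form $M$ from $\mathbb R/\mathbb Z\times[0,1]$ by gluing $(x,1)$ to $(Tx,0)$. In the coordinate $x-sy$, the time-one map of the flow with velocity $(s,1)$ is $T_s$. Put
$$f_s=1_A(x-sy),\qquad g_s=1_B(x-sy)-|B| .$$
We must show that the correlation of $g_s$ and $f_s$ at time $n$, integrated over $s\in[0,1]$, tends to zero.

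Both functions depend continuously on $s$ in $L^2$, so we may freeze them on short intervals of $s$. Part (B), with speed $\rho=\sqrt{1+s^2}$, handles the component of $g_s$ in $\mathcal E^\perp$. Since $g_s$ is orthogonal to functions of $y$, its plane wave components have $k_1\ne0$. Their phases $e(n(k_1s+k_2))$ integrate to $o(1)$. Uniformity in $A$ and $B$ follows from equicontinuity in their endpoints.

Let $\epsilon_j\downarrow0$ bound the error for all $n\ge j$. The number of $k\le N$ with $T_s^{n_k}x\in B_k$ has variance at most $N^2v_N$, where
$$v_N=\frac1N\Big(1+2\sum_{j\le N}\epsilon_j\Big)\downarrow0 .$$
Take $\varepsilon_N=\min(1,v_N^{1/4})$. The mean is then at least $N\varepsilon_N\ge N^{3/4}$, and the ratio of the variance to the squared mean tends to zero. By Chebyshev's inequality, the total number of visits is almost surely infinite. ∎
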